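\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\type}{type}
\newcommand{\co}{/\!\!/}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\sA}{\mathscr A}
\newcommand{\sD}{\mathscr D}
\newcommand{\sF}{\mathscr F}
\newcommand{\sJ}{\mathscr J}
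\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sP}{\mathscr P}
\newcommand{\sT}{\mathscr T}
\newcommand{\sV}{\mathscr V}

\title{Redshift for equivariant algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a redshift theorem for equivariant algebraic $K$-theory. For every finite group $G$ and every $p$-local commutative ring $G$-spectrum $R$, we determine the subgroups and the positive chromatic heights at which the genuine $G$-spectrum $K_G(R)$ is nonzero. The answer is given by the twisted Hochschild homology of the geometric fixed points of $R$. Twists of order prime to $p$ raise the height by one, and the other twists do not raise it.

For finite localizations of the sphere, the question at height zero concerns Euler characteristics of fixed points. We answer it for every thick ideal of finite spectra over an abelian $p$-group $A$. In particular, $A$ acts on a finite $K(n)$-acyclic complex whose fixed set has Euler characteristic different from one if and only if $A$ has rank at least $n+2$.
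\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction and statements of results}

Algebraic $K$-theory makes spectra out of categories, and the redshift theorem says how complicated those spectra are. Fix a prime $p$. Let $T(k)$ be a $v_k$-telescope, with $T(0)=H\bQ$. The \emph{height} $\hgt B$ of a commutative ring spectrum $B$ is the supremum of the $k\geq 0$ such that $L_{T(k)}B\neq 0$, and it is $-1$ if there is no such $k$. If $B$ is $p$-local and $\hgt B\geq 0$, then
\[ \hgt K(B)=\hgt B+1. \]
The upper bound was proved in \cite{CMNN,LMMT} and the lower bound in \cite{Yuan,BSY}.

For a finite group $G$, Guillou, May, Merling, and Osorno \cite{GMMO} construct genuine $G$-spectra from symmetric monoidal $G$-categories. Their basic examples come from categories with $G$-action by passage to homotopy fixed points. We use the stable form of this construction \cite{Bar,BGS}, which also splits cofiber sequences, and we ask at which subgroups and heights its output is nonzero. A commutative ring $G$-spectrum $R$ gives a commutative ring $G$-spectrum $K_G(R)$ whose $H$-fixed points are the $K$-theory of the compact $R$-modules in $H$-spectra. The restriction of $K_G(R)$ to $H$ is $K_H(R)$, so it suffices to understand the geometric fixed points $\Phi^GK_G(R)$.

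We need two notations. For an automorphism $g$ of a commutative ring spectrum $S$, let $S\co g$ be the coequalizer of $g$ and the identity in commutative ring spectra. This is the twisted Hochschild homology $\THH(S;Sg)$, the ring of functions on the derived fixed locus of $g$. For an element $g$ of a finite group, let $\varepsilon(g)=1$ if the order of $g$ is prime to $p$, and let $\varepsilon(g)=0$ otherwise. We prove the following theorem in \S\ref{redshift}.

\begin{thm}\label{main}
Let $G$ be a finite group, let $R$ be a $p$-local commutative ring $G$-spectrum, and let $k\geq 1$. Then $L_{T(k)}\Phi^GK_G(R)\neq 0$ if and only if there are a normal subgroup $N$ with cyclic quotient and a generator $g$ of $G/N$ such that
\[ k\leq \hgt\big((\Phi^NR)\co g\big)+\varepsilon(g). \]
\end{thm}

The term $N=G$ contributes $\hgt\Phi^GR+1$. When it dominates, the expected form of redshift holds.

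\begin{cor}
Let $G$ be a $p$-group. If $\hgt\Phi^GR=n\geq 0$ and $\hgt\Phi^NR\leq n+1$ whenever $G/N$ is cyclic, then $\hgt\Phi^GK_G(R)=n+1$.
\end{cor}

In general the other terms matter, and the answer is not a function of the heights of the $\Phi^HR$.

\begin{exmp}
Let $G=C_p$ and let $E$ be the Borel $G$-spectrum of a Lubin--Tate spectrum of height $n\geq 1$ with trivial action. Let $R=F(S^1_+,E)$, where $G$ rotates the circle, and let $R'=F(G_+,E)$. Both have underlying height $n$, and $\Phi^GR=\Phi^GR'=0$. A rotation is homotopic to the identity, so $(\Phi^eR)\co g$ has height $n$, whereas $(\Phi^eR')\co g=0$. Thus $\Phi^GK_G(R)$ has height $n$, while $\Phi^GK_G(R')$ vanishes at all positive heights.
\end{exmp}

Height zero requires different methods. Let $\sT_G$ be the category of compact $p$-local $G$-spectra. If $R$ is the finite localization of the sphere away from a thick tensor ideal $\sJ\subset \sT_G$, the question is whether $\sJ$ contains an object whose fixed points have nonzero Euler characteristic. For ordinary homology, questions of this kind go back to Oliver \cite{Oliver}. The Lefschetz formula gives an obstruction, and we show in \S\ref{euler} that for abelian $p$-groups it is the only one.

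\begin{thm}\label{oliver}
Let $A$ be a finite abelian $p$-group. The following conditions on a thick tensor ideal $\sJ\subset\sT_A$, with associated finite localization $R$ of $\bS_{(p)}$, are equivalent.
\begin{enumerate}[(i)]
\item $\Phi^AK_A(R)$ is rationally trivial.
\item Some $X\in\sJ$ has $\chi(\Phi^AX)\neq 0$.
\item Whenever $A/H$ is cyclic, some $Y\in \sJ$ has $\bQ\otimes\Phi^HY\neq 0$.
\end{enumerate}
In particular, there is a finite $A$-complex $Y$ with the $K(n)$-homology of a point and with $\chi(Y^A)\neq 1$ if and only if $\rk A\geq n+2$.
\end{thm}

We now return to categories with $G$-action. An idempotent complete stable $\infty$-category $\sA$ with $G$-action gives a $G$-spectrum $K_G(\sA)$ with $H$-fixed points $K(\sA^{hH})$. We say that $\sA$ is $L_n^f$-local if it is linear over $L_n^f\bS_{(p)}$. Together, the two theorems show that each unit of rank costs one height.

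\begin{thm}\label{borel}
Let $A$ be a finite abelian $p$-group of rank $r$ and let $n,k\geq 0$.
\begin{enumerate}[(i)]
\item If $k>n+1-r$, then $L_{T(k)}\Phi^AK_A(\sA)=0$ for every $L_n^f$-local $\sA$ with $A$-action.
\item If $k\leq n+1-r$, then $L_{T(k)}\Phi^AK_A(\Perf(B))\neq 0$ for every $p$-local commutative ring spectrum $B$ of height $n$ with trivial action.
\end{enumerate}
\end{thm}

There is also an induction theorem of Artin type for all finite groups.

\begin{cor}\label{artin}
Let a finite group $G$ act on an $L_n^f$-local $\sA$. Then $K_*(\sA^{hG})\otimes\bQ$ is generated by transfers from subgroups that have no subquotient isomorphic to $C_p^{n+2}$.
\end{cor}

The closest earlier work is that of Clausen, Mathew, Naumann, and Noel \cite{CMNN}. Their vanishing and descent theorems give the range $k\geq n+1$ of Theorem \ref{borel}(i). They prove the case $k=0$ over $KU$, and over Lubin--Tate spectra when $p=2$, and they conjecture it over Lubin--Tate spectra at odd primes. Our arguments take place over the sphere and need no complex orientation of $\sA$. Burklund and Clausen have announced Galois descent for $T(n+1)$-local $K$-theory for all finite groups; see \cite[Remark 3.30]{Jin}. Their result overlaps with the Galois case of Theorem \ref{twisted}(iii) below. We have not seen their proof and do not use their result.

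We do not settle height zero for arbitrary $R$, or Theorem \ref{oliver} for nonabelian groups; see Problem \ref{problem}.

\subsection*{Acknowledgements}
Several ideas are borrowed. The passage from $K$ to $\TC$ at positive heights is due to Land, Mathew, Meier, and Tamme \cite{LMMT}. For untwisted group rings, cyclic induction for $\TC$ is due to L\"uck, Reich, Rognes, and Varisco \cite{LRRV}, and the analysis of the Frobenius goes back to \cite{BHM}. The isotropy filtration is a form of L\"uck's splitting \cite{Luck}, and Lemma \ref{conc} is modelled on the concentration theorems of Segal and Thomason \cite{ThLef}. The use of symmetric group idempotents to turn dimension bounds into vanishing is due to J.~Smith. Kuhn and Lloyd \cite{KL} brought it into fixed point theory.

\section{Chromatic and equivariant preliminaries}

\subsection{Nonequivariant results}

We work with $\infty$-categories. Ring spectra are $E_1$ and commutative ring spectra are $E_\infty$. A commutative ring $G$-spectrum is a commutative algebra in genuine $G$-spectra; no norms are required. We write $K$ for nonconnective $K$-theory, $\TC$ for $p$-complete topological cyclic homology, and $\bT$ for the circle group. We quote the following results.

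\begin{thm}\label{quote}
Let all ring spectra be $p$-local.
\begin{enumerate}[(i)]
\item A $T(k)$-acyclic commutative ring spectrum is $T(k+1)$-acyclic, for $k\geq 0$ \cite{Hahn}. A ring spectrum is $T(k)$-acyclic if and only if it is $K(k)$-acyclic \cite[\S2]{LMMT}.
\item For $k\geq 1$, a $T(k-1)\oplus T(k)$-equivalence of ring spectra induces a $T(k)$-equivalence on $K$-theory \cite[Purity Theorem]{LMMT}.
\item For $k\geq 2$ and connective $a$, the trace $K(a)\to \TC(a)$ is a $T(k)$-equivalence \cite[\S4]{LMMT}.
\item For a map of connective ring spectra that is an isomorphism on $\pi_0$, relative $K$ and relative $\TC$ agree modulo $p$ \cite{DGM}. Both vanish modulo $p$ if the rings are rational.
\item $\TC/p$ preserves colimits of connective cyclotomic spectra \cite[\S2]{CMM}.
\item If $B$ is commutative and $L_{T(k)}B\neq 0$, then $L_{T(k+1)}K(B)\neq 0$. If also $k\geq 1$, then $B$ maps to a Lubin--Tate spectrum of height $k$ \cite{BSY}.
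\item For a $\bQ$-algebra $a$ and a finite $p$-group $P$, the assembly map $K(a)_{hP}\to K(a[P])$ is a $T(1)$-equivalence \cite[Theorem C and Proposition 4.1]{CMNN}.
\end{enumerate}
\end{thm}

\subsection{Equivariant algebraic $K$-theory}

For a finite $G$-set $T$, let $\Perf_R(T)$ be the category of compact $R$-modules in $G$-spectra parametrized by $T$. For $T=G/H$ these are the compact $R$-modules in $H$-spectra. Restriction and induction satisfy base change and the projection formula. Therefore $T\mapsto K(\Perf_R(T))$ is a commutative ring $G$-spectrum $K_G(R)$, naturally in $R$ \cite{Bar,BGS}. See also \cite[\S2]{CMNN} and, for norms, \cite{HR}.

Let $\sP$ be the family of proper subgroups of $G$. For a covariant functor $E$ on $G$-orbits, put
\[ \Phi^GE=\mathrm{cofib}\Big(\mathop{\mathrm{colim}}_{G/H,\ H\in\sP}E(G/H)\longrightarrow E(G/G)\Big). \]
Applied to the fixed points and transfers of a $G$-spectrum, this gives its geometric fixed points. Let $e_G$ be the idempotent of the Burnside ring with $|G|$ inverted whose mark is $1$ at $G$ and $0$ at proper subgroups. After inverting $|G|$, we have $\Phi^GX\simeq e_GX^G$ for every $G$-spectrum $X$.

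\begin{defn}
Let a finite group $W$ act on a ring spectrum $a$. For a finite $W$-set $U$, let $a\langle U\rangle$ be the spectral category with object set $U$, with morphism spectra $\bigoplus_{wu=u'}a\cdot w$ from $u$ to $u'$, and with composition $(xw)(x'w')=x\,w(x')\,ww'$. Define
\[ \kappa_W(a)=\Phi^WK(a\langle-\rangle)\qquad\text{and}\qquad \tau_W(a)=\Phi^W\TC(a\langle-\rangle). \]
\end{defn}

Modules over $a\langle U\rangle$ are $a$-modules in $\Fun(U_{hW},\Sp)$. In particular, $a\langle W/H\rangle$ is Morita equivalent to the twisted group ring $a[H]$.

\subsection{The isotropy filtration}

\begin{prop}\label{filter}
The spectrum $\Phi^GK_G(R)$ has a finite filtration with quotients $\kappa_{G/N}(\Phi^NR)$, one for each normal subgroup $N$. It is $T(k)$-acyclic if and only if all of these quotients are.
\end{prop}

\begin{proof}
Choose families $\emptyset=\sF_0\subset\cdots\subset\sF_l$, ending with all subgroups, that grow by one conjugacy class at a time. Put $R_i=R\otimes\widetilde E\sF_i$, so that $R_0=R$ and $R_l=0$. Let $N$ represent the class added at step $i$, let $W$ be its Weyl group, and put $S=\Phi^NR$.

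Over each $T$, extension of scalars from $R_{i-1}$ to $R_i$ is a localization. Its kernel consists of the modules whose geometric fixed points vanish away from the conjugates of $N$. The kernel is generated by compact objects, namely those induced from the unit along maps $G/N\to T$. The functor $\Phi^N$ identifies it with the $S$-modules in $\Fun((T^N)_{hW},\Sp)$. This identification commutes with restriction, hence also with induction. By Neeman's localization theorem \cite{Neeman}, we obtain a fiber sequence
\begin{equation}\label{stratum}
K(S\langle T^N\rangle)\longrightarrow K(\Perf_{R_{i-1}}(T))\longrightarrow K(\Perf_{R_i}(T))
\end{equation}
of covariant functors of $T$.

Extend $K(S\langle-\rangle)$ to a colimit preserving functor $E$ on genuine $W$-spaces. Passage to $N$-fixed points preserves colimits. Hence the fiber of $\Phi^GK_G(R_{i-1})\to\Phi^GK_G(R_i)$ is the cofiber of $E((E\sP)^N)\to E(*)$. If $N$ is not normal, then $(E\sP)^N$ is $W$-contractible and this cofiber is zero. If $N$ is normal, then $(E\sP)^N$ is the universal space for the proper subgroups of $W$, and the cofiber is $\kappa_W(S)$.

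This gives the filtration and one implication. For the other, each $\Phi^GK_G(R_i)$ is an algebra over $\Phi^GK_G(R)$. If the latter is acyclic, so are all of the former, and so are the fibers of the maps between them.
\end{proof}

Suppose that $S$ is commutative and $|W|$ is invertible in $S$. Then the Borel spectrum $F(EW_+,S)$ has trivial geometric fixed points at all nontrivial subgroups. Thus $\kappa_W(S)\simeq \Phi^WK_W(F(EW_+,S))$ is a commutative ring spectrum, naturally in $S$. If moreover $|W|$ is prime to $p$, then $\kappa_W(S)_{(p)}\simeq e_WK(S[W])_{(p)}$.

\section{Twisted group rings and their cyclic homology}

\subsection{The decomposition by conjugacy classes}

\begin{prop}\label{TC}
Let $W$ act on a connective ring spectrum $a$, and let $X(a)$ be the cyclotomic spectrum $\Phi^W\THH(a\langle-\rangle)$. Then $\tau_W(a)/p\simeq\TC(X(a))/p$, and the following hold.
\begin{enumerate}[(i)]
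\item Naturally in $a$, the underlying spectrum of $X(a)$ is $\bigoplus_g\THH(a;ag)_{hW}$, where $g$ runs over the elements that generate $W$.
\item If $W$ is cyclic of order divisible by $p$, then $\tau_W(a)/p\simeq \Sigma X(a)_{h\bT}/p$.
\end{enumerate}
\end{prop}

\begin{proof}
The first statement is Theorem \ref{quote}(v).

Represent $a$ by a flat symmetric ring spectrum with strict $W$-action. In degree $q$, the cyclic bar construction of $a\langle U\rangle$ is a sum of copies of $a^{\otimes(q+1)}$, indexed by the tuples $(u;w_0,\dots,w_q)$ such that $w_0\cdots w_q$ fixes $u$. The cyclic operators preserve the conjugacy class $c$ of $w_0\cdots w_q$. This gives a natural $\bT$-equivariant decomposition
\[ \THH(a\langle U\rangle)\simeq\bigoplus_c\THH_c(U). \]
Let $g\in c$ have centralizer $Z(g)$. Then
\begin{equation}\label{class}
\THH_c(U)\simeq \big(U^g_+\otimes\THH(a;ag)\big)_{hZ(g)}.
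\end{equation}
To see this, take a simplex $(v_0,\dots,v_q)$ of $EW$ and a point $u'\in U^g$. Send $(x_0g,x_1,\dots,x_q)$ to the cycle of morphisms
\[ (v_q^{-1}x_0gv_0,\ v_0^{-1}x_1v_1,\ \dots,\ v_{q-1}^{-1}x_qv_q) \]
between the objects $v_i^{-1}u'$. This defines a simplicial map that is invariant under the free diagonal action of $Z(g)$. It induces an isomorphism from the quotient, because a tuple $(w_i)$ with product in $c$ determines $(v_i)$ up to $Z(g)$.

If $g$ does not generate $W$, then the colimit of $U^g$ over the proper orbits is $(E\sP)^g\simeq *$, so $c$ contributes nothing to $X(a)$. If $g$ generates $W$, then $U^g$ is empty for all proper orbits. This proves (i). It also shows that the cyclotomic map $\pi\colon \THH(a[W])\to X(a)$ is, $\bT$-equivariantly, the projection onto the summands indexed by generators.

For (ii), recall that the Frobenius $\varphi$ of $\THH(a[W])$ factors $\bT$-equivariantly through the realization of the degreewise $C_p$-Tate construction of the $p$-fold edgewise subdivision \cite[III.2]{NS}. A tuple in the subdivision that is fixed by $C_p$ has a $p$th power as its product. A generator of $W$ is not a $p$th power. Hence, in each degree, $C_p$ permutes freely the summands that belong to generators, and their Tate construction vanishes. It follows that $\varphi_{X(a)}\circ\pi\simeq\pi^{tC_p}\circ\varphi$ is equivariantly null. Since $\pi$ has an equivariant section, $\varphi_{X(a)}$ is equivariantly null. By \cite[II.4]{NS}, $\TC(X(a))$ is then the $p$-completion of the fiber of the canonical map $X(a)^{h\bT}\to X(a)^{t\bT}$. That fiber is $\Sigma X(a)_{h\bT}$.
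\end{proof}

\subsection{Coinvariants of commutative ring spectra}

If $W$ acts on a commutative ring spectrum $S$, write $S\co W$ for the colimit over $BW$ in commutative ring spectra. We give it the trivial action, so that $S\to S\co W$ is equivariant. Both $S\co W$ and $S\co g$ preserve connectivity and $T(k)$-equivalences, since they are colimits.

\begin{lem}\label{conc}
Let $C=\langle g\rangle$ have order prime to $p$ and act on a $p$-local commutative ring spectrum $S$. Then $S\co g\to (S\co C)\co g$ is an equivalence. Consequently $\hgt (S\co g)=\hgt (S\co C)$, and if $S$ is connective, then $\tau_C(S)\to\tau_C(S\co C)$ is an equivalence modulo $p$.
\end{lem}

\begin{proof}
Both sides preserve geometric realizations in $S$. We may therefore assume that $S=\Sym(M)$ is free on a $p$-local spectrum $M$ with $C$-action. The map is then obtained by applying $\Sym$ to $M_{h\bZ}\to (M_{hC})_{h\bZ}$, where $\bZ$ acts through $g$. This is an equivalence because $1-g$ acts invertibly on the homotopy groups of the fiber of $M\to M_{hC}$.

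The ring $(S\co C)\co g=\THH(S\co C)$ admits ring maps to and from $S\co C$, which gives the equality of heights. The last claim follows from Proposition \ref{TC}(i), applied to all generators.
\end{proof}

\begin{lem}\label{faithful}
Let $Q$ be $\bT$ or a cyclic $p$-group, let $Y$ be a spectrum with $Q$-action, and let $k\geq 1$. If $Y_{hQ}$ is $K(k)$-acyclic, then so is $Y$.
\end{lem}

\begin{proof}
For $Q=\bT$, use the cofiber sequence $Y\to Y_{h\bT}\to(Y\otimes S^{\mathbb C})_{h\bT}$ and the Thom isomorphism. For $Q=\langle\sigma\rangle\subset\bT$, we have $Y_{hQ}\simeq(\Ind_Q^{\bT}Y)_{h\bT}$, and the underlying spectrum of $\Ind_Q^\bT Y$ is the cofiber of $1-\sigma$. By the first case, $1-\sigma$ is invertible on $K(k)_*Y$. It is also nilpotent, since $K(k)_*Y$ is an $\mathbb F_p[Q]$-module.
\end{proof}

\section{The equivariant redshift theorem}\label{redshift}

\subsection{The statement for twisted group rings}

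By Proposition \ref{filter}, Theorem \ref{main} follows from the next result.

\begin{thm}\label{twisted}
Let a finite group $W$ act on a $p$-local commutative ring spectrum $S$ with connective cover $s$, and let $k\geq 1$.
\begin{enumerate}[(i)]
\item If $W$ is not cyclic, then $\kappa_W(S)$ is $T(k)$-acyclic.
\item If $W$ is cyclic of order divisible by $p$, then
\[ L_{T(k)}\kappa_W(S)\simeq L_{T(k)}\Sigma X(s)_{h\bT}. \]
This vanishes if and only if $\hgt (S\co g)<k$ for all generators $g$.
\item If $W=\langle g\rangle$ has order prime to $p$, then $\kappa_W(S)$ is $T(k)$-acyclic if and only if $\hgt (S\co g)<k-1$.
\end{enumerate}
\end{thm}

\subsection{The comparison with cyclic homology}

\begin{lem}\label{compare}
For $k\geq 2$, the spectra $\kappa_W(S)$ and $\tau_W(s)$ are $T(k)$-equivalent. For $k=1$ there is a $T(1)$-local fiber sequence
\[ \mathrm{fib}\big(\tau_W(s)\to\tau_W(\pi_0s)\big)\longrightarrow\kappa_W(S)\longrightarrow\kappa_W(S[1/p]). \]
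\end{lem}

\begin{proof}
All maps below are natural for the categories $S\langle U\rangle$, so we may check them on $D=S[H]$, whose connective cover is $a=s[H]$. The map $a\to D$ is a $T(j)$-equivalence for all $j\geq 1$. The case $k\geq 2$ thus follows from Theorem \ref{quote}(ii) and (iii).

Let $F(D)$ be the fiber of $K(D)\to K(D[1/p])$. By the localization theorem, $F(D)\simeq K(D\otimes\mathrm{End}(\bS/p))$. These rings are rationally trivial, so $F(a)\to F(D)$ is a $T(1)$-equivalence by Theorem \ref{quote}(ii). The maps
\[ K(a[1/p])\longrightarrow K(\pi_0a[1/p])\longleftarrow K(\pi_0a) \]
are $T(1)$-equivalences by Theorem \ref{quote}(iv) and (ii). Hence $F(a)$ is $T(1)$-equivalent to the fiber of $K(a)\to K(\pi_0a)$. By Theorem \ref{quote}(iv), we may replace $K$ by $\TC$ in this fiber.
\end{proof}

At height one we therefore need information about rational ring spectra.

\begin{lem}\label{rat1}
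If $S$ is rational and $W$ is not cyclic of order prime to $p$, then $\kappa_W(S)$ is $T(1)$-acyclic.
\end{lem}

\begin{proof}
Since $\kappa_W(S)$ is an algebra over $\kappa_W(\bQ)$, we may take $S=\bQ$. If $W$ is not cyclic, Artin induction shows that the ring $\kappa_W(\bQ)$ is rationally trivial, and Theorem \ref{quote}(i) applies.

Otherwise $W=C\times P$, where $|C|$ is prime to $p$ and $P$ is a nontrivial $p$-group. Let $M$ be the $W$-spectrum with fixed points $K(\bQ[H])$. On $(C'\times P')$-fixed points, $EP_+\otimes M\to M$ is the assembly map $K(\bQ[C'])_{hP'}\to K(\bQ[C'][P'])$. This is a $T(1)$-equivalence by Theorem \ref{quote}(vii). Hence so is $0=\Phi^W(EP_+\otimes M)\to\Phi^WM$.
\end{proof}

The remaining case uses some algebraic geometry, and we give its proof in \S\ref{appendix}.

\begin{prop}\label{rat2}
If $S$ is rational, $C$ is cyclic of order prime to $p$, and $S\co C=0$, then $\kappa_C(S)$ is $T(1)$-acyclic.
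\end{prop}

\subsection{The proof of the redshift theorem}

\begin{proof}[Proof of Theorem \ref{twisted}(i) and (ii)]
In these cases $\kappa_W(S)$ is $T(k)$-equivalent to $\tau_W(s)$ for all $k\geq 1$. For $k=1$ this uses Lemmas \ref{compare} and \ref{rat1} and the $T(1)$-acyclicity of $\tau_W(\pi_0s)$. The latter follows from Proposition \ref{TC}, because $X(\pi_0s)$ is built by colimits from spectra that admit $H\bZ$-module structures.

Proposition \ref{TC} now gives (i) and the formula in (ii). It also gives the vanishing in (ii), since $s\co g\to S\co g$ is a $T(k)$-equivalence.

Conversely, suppose that $\hgt(S\co g)\geq k$ for some generator $g$. Then $s\co g$ is not $K(k)$-acyclic. Write $W=C\times P$ as above. The spectrum $(s\co g)_{hC}\simeq(s\co g)^{hC}$ is a ring that maps to $s\co g$, so it is not $K(k)$-acyclic. Lemma \ref{faithful} for $P$ shows that $X(s)$ is not $K(k)$-acyclic. The same lemma for $\bT$ shows that $X(s)_{h\bT}$ is not $K(k)$-acyclic. It is therefore not $T(k)$-acyclic.
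\end{proof}

\begin{proof}[Proof of Theorem \ref{twisted}(iii)]
Write $C=W$ and $d=|C|$. By Lemma \ref{conc}, we may replace $\hgt(S\co g)$ by $\hgt(S\co C)$.

Suppose that $\hgt(S\co C)\geq k-1$. Let $B=(S\co C)\otimes\bS_{(p)}[\zeta_d]$ with trivial action, where $\bS_{(p)}[\zeta_d]$ is the finite \'etale extension with $\pi_0=\bZ_{(p)}[\zeta_d]$. This ring has the same height as $S\co C$. For $H\leq C$, the ring $B[H]$ is a product of copies of $B$ indexed by the characters of $H$. Thus $K_*(B[C])\cong K_*(B)\otimes R(C)$ as rings, where $R(C)$ is the complex representation ring. Since $e_CR(C)_{(p)}\cong\bZ_{(p)}[\zeta_d]$, the $K(B)_{(p)}$-module $\kappa_C(B)_{(p)}$ is free of positive rank. It is not $T(k)$-acyclic, by Theorem \ref{quote}(vi). There is a ring map $\kappa_C(S)\to\kappa_C(B)$, so $\kappa_C(S)$ is not $T(k)$-acyclic.

Now suppose that $\hgt(S\co C)<k-1$, and put $b=s\co C$. If $k\geq 2$, then $b$ is $T(k-1)\oplus T(k)$-acyclic. Lemmas \ref{compare} and \ref{conc} give $T(k)$-local equivalences
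\[ \kappa_C(S)\simeq\tau_C(s)\simeq\tau_C(b)\simeq\kappa_C(b), \]
and the last term is acyclic by Theorem \ref{quote}(ii).

If $k=1$, then $S[1/p]\co C=0$, so $\kappa_C(S[1/p])$ is acyclic by Proposition \ref{rat2}. Put $b'=(\pi_0s)\co C$. By Lemmas \ref{compare} and \ref{conc}, it remains to show that $\tau_C(b)\to\tau_C(b')$ is a $T(1)$-equivalence. The map $b\to b'$ is an isomorphism on $\pi_0$. Both rings are $T(1)$-acyclic, because $S\co C$ is so by Theorem \ref{quote}(i). By Theorem \ref{quote}(iv) and (ii), the fiber of $\TC(b[H])\to\TC(b'[H])$ is $T(1)$-equivalent to the fiber of $K(b[H][1/p])\to K(b'[H][1/p])$. That fiber vanishes modulo $p$, by Theorem \ref{quote}(iv).
\end{proof}

\section{Euler characteristics of fixed points}\label{euler}

\subsection{Finite equivariant spectra}

The type of a finite $p$-local spectrum is the least $m$ such that its $K(m)$-homology is nonzero. The \emph{type function} of $X\in\sT_G$ is $H\mapsto \type\Phi^HX$. We need two known results.

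\begin{thm}[\cite{BS,BHN}]\label{types}
Let $A$ be an abelian $p$-group. A function $f$ is the type function of an object of $\sT_A$ if and only if $f(H)\leq f(H')+\rk(H'/H)$ for all $H\leq H'$. The thick tensor ideal generated by such an object is
\[ \sJ_f=\{X\mid \type\Phi^HX\geq f(H)\text{ for all }H\}. \]
\end{thm}

We call these functions \emph{admissible}.

\begin{thm}[\cite{Arone,AL}]\label{AL}
For $j\geq 1$ there is a finite $C_p^{2j}$-spectrum whose underlying type is at least $j$ and whose geometric fixed points have nonzero Euler characteristic.
\end{thm}

It is the suspension spectrum of the unreduced suspension of the space of proper orthogonal decompositions of $\mathbb C^{p^j}$. The group acts through its irreducible projective representation of dimension $p^j$. The bound on the type is due to Arone \cite{Arone}, following Mitchell \cite{Mitchell}; see also \cite{BHN}. The fixed set of the decomposition space is the symplectic Tits building \cite[Theorem 1.2]{AL}, a wedge of $p^{j^2}$ spheres of dimension $j-1$.

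\begin{lem}\label{burnside}
For a $p$-group $G$, the ring $K_0(\sT_G)$ is the Burnside ring, and $[X]$ has marks $\chi(\Phi^HX)$. In particular, $e_G[X]=\chi(\Phi^GX)e_G$.
\end{lem}

\begin{proof}
Use \eqref{stratum} with $R=\bS_{(p)}$ and $T=G/G$. Since $\bZ_{(p)}[W]$ is local, $K_0(\bS_{(p)}[W])$ is generated by the free module, which corresponds to $G/N_+$. By descending induction on $i$, the orbits generate $K_0(\Perf_{R_i}(G/G))$. For $i=0$ the marks show that they are independent.
\end{proof}

\subsection{Schur functors}

For $d\geq 1$, let $\lambda$ be the partition $((p-1)d,(p-1)(d-1),\dots,p-1)$, and put $q=|\lambda|$. The hook lengths in its first column are $p-1,2p-1,\dots,dp-1$. Every hook length has the form $\beta-\gamma$, where $\beta$ is in this list and $0\leq\gamma<\beta$ is not. So all hook lengths are prime to $p$. The Young symmetrizer divided by their product is therefore an idempotent of $\bZ_{(p)}[\Sigma_q]$.

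In any idempotent complete, $p$-local, stably symmetric monoidal $\infty$-category, let $\mathbf S_d(Y)$ be the image of this idempotent on $Y^{\otimes q}$. Exact symmetric monoidal functors commute with $\mathbf S_d$.

\begin{lem}\label{schur}
\begin{enumerate}[(i)]
\item The class of $\mathbf S_d(Y)$ in $K_0$ depends only on the class of $Y$.
\item $\mathbf S_d(\bQ^d)\neq 0$.
\item $\mathbf S_d(Y)=0$ if $Y$ is a sum of fewer than $d$ $p$-local spheres.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the equivalence relation on objects generated by $Y\sim Y'\oplus Y''$ for cofiber sequences $Y'\to Y\to Y''$. It respects sums, and $Y\oplus\Sigma Y\sim 0$. Its set of classes is therefore $K_0$. Regard $Y'\to Y$ as a filtered object. Passage to the associated graded is symmetric monoidal, so $\mathbf S_d(Y)$ has a finite filtration with associated graded $\mathbf S_d(Y'\oplus Y'')$. This proves (i).

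A graded $\bQ$-vector space with even part of dimension $a$ and odd part of dimension $b$ is killed by $\mathbf S_d$ if and only if $\lambda_{a+1}>b$ \cite[1.9]{Deligne}. This gives (ii). If $a+b<d$, then $\lambda_{a+1}\geq d-a>b$. In (iii), $\mathbf S_d(Y)$ is thus a rationally trivial retract of a finite sum of $p$-local spheres, so it is zero.
\end{proof}

\subsection{The vanishing of idempotents at one height}

Let $\sD_m(G)$ be the category of dualizable $T(m)$-local spectra with $G$-action. Localization of underlying spectra gives an exact symmetric monoidal functor $\sT_G\to\sD_m(G)$.

\begin{prop}\label{local}
If $V$ is an elementary abelian $p$-group of rank $r\geq m+2$, then $e_V$ maps to zero in $K_0(\sD_m(V))\otimes\bQ$.
\end{prop}

\begin{proof}
By Lemma \ref{burnside}, it suffices to find $Y\in\sT_V$ with $\chi(\Phi^VY)\neq0$ whose class in $K_0(\sD_m(V))$ is zero. If $r\geq 2m+2$, inflate the spectrum of Theorem \ref{AL} with $j=m+1$. We proceed by descending induction on $r$, and so assume the result for $V\times C_p$.

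Let $\pi\colon V\times C_p\to V$ be the projection. Homotopy orbits for $C_p$ define an exact functor $\pi_!\colon\sD_m(V\times C_p)\to\sD_m(V)$. Indeed, $T(m)$-local homotopy orbits and homotopy fixed points agree \cite{Kuhn}. For dualizable $M$ this gives $F(M_{hC_p},-)\simeq (DM)_{hC_p}\otimes-$, so $M_{hC_p}$ is dualizable.

The subgroups that project onto $V$ are $V\times C_p$ and the $p^r$ graphs $\Gamma$ of homomorphisms $V\to C_p$. Comparison of marks gives
\[ \pi^*e_V=e_{V\times C_p}+\frac1p\sum_\Gamma\Ind_\Gamma^{V\times C_p}e_\Gamma. \]
Map this equation to $K_0(\sD_m(V\times C_p))\otimes \bQ$, where $e_{V\times C_p}$ vanishes, and apply $\pi_!$. The functor $\pi_!\Ind_\Gamma^{V\times C_p}$ is induced by the isomorphism $\Gamma\cong V$. The functor $\pi_!\pi^*$ is the tensor product with $M=L_{T(m)}\Sigma^\infty_+BC_p$, on which $V$ acts trivially. Therefore
\[ e_V[M]=c\,e_V,\qquad\text{where } c=p^{r-1}>p^m. \]

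Choose a finite sum $Z$ of orbits and suspensions of orbits such that $[Z]=\nu e_V$ for an integer $\nu>0$. After replacing $Z$ by a multiple, we have $[Z][M]=c[Z]$ in $K_0(\sD_m(V))$ itself. The underlying spectrum of $Z$ is a sum of, say, $z$ spheres. Choose $j$ such that $d=\nu c^j$ is larger than $zp^{mj}$, and define
\[ Y=\mathbf S_d(Z^{\oplus c^j})\in\sT_V. \]
Lemma \ref{schur}(i) and (ii), applied in $\Perf(\bQ)$, give $\chi(\Phi^VY)=\dim\mathbf S_d(\bQ^d)\neq 0$. Lemma \ref{schur}(i), applied in $\sD_m(V)$, shows that $Y$ has the same class there as $Y'=\mathbf S_d(Z\otimes M^{\otimes j})$.

It remains to show that $Y'=0$. Let $E$ be a Lubin--Tate spectrum of height $m$, or $H\bQ$ if $m=0$. The functor $L_{K(m)}(E\otimes-)$ is symmetric monoidal and sends $M$ to a free module of rank $p^m$. It therefore sends $Z\otimes M^{\otimes j}$ to the image of a sum of $zp^{mj}<d$ spheres. By Lemma \ref{schur}(iii), $Y'$ is $K(m)$-acyclic. Since $Y'$ is dualizable, its endomorphism ring is $K(m)$-acyclic. That ring is $T(m)$-local, so it is zero by Theorem \ref{quote}(i).
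\end{proof}

\subsection{The construction of finite complexes}

\begin{thm}\label{exist}
For every abelian $p$-group $A$ there is an $X\in\sT_A$ such that $\chi(\Phi^AX)\neq0$ and $\type\Phi^HX\geq\rk(A/H)-1$ for all $H$.
\end{thm}

\begin{proof}
By inflation from $A/pA$, we may assume that $A$ is elementary abelian. The function $f_0(H)=\max(\rk(A/H)-1,0)$ is admissible. So is every function $f$ with
\[ \min(f_0,m)\leq f\leq\min(f_0,m+1). \]
Indeed, for $H<H'$, either $f(H')\geq m$ and the required inequality is clear, or $f(H')=f_0(H')$. We can thus pass from $0$ to $f_0$ through admissible functions by raising one value at a time.

Consider one step from $f$ to $f'$, in which $f(H)=m$ is raised to $m+1$. Then $W=A/H$ has rank at least $m+2$. Given $X\in\sJ_f$ with $\chi(\Phi^AX)\neq 0$, we shall find such an object in $\sJ_{f'}$. Starting from the sphere, this proves the theorem.

Let $\sM\subset\sD_m(W)$ be the thick subcategory generated by $W_+\otimes L_{T(m)}F$, where $F$ is finite of type $m$. It is a tensor ideal, because the product of $L_{T(m)}F$ with a dualizable object is compact in $T(m)$-local spectra. We claim that $\Psi=L_{T(m)}\Phi^H$ embeds $\sJ_f/\sJ_{f'}$ as a dense full subcategory of $\sM$.

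Let $L$ be the finite localization away from $\sJ_{f'}$. By \cite{Neeman}, $L$ embeds $\sJ_f/\sJ_{f'}$ fully faithfully in the compact $L$-local $A$-spectra. By \cite[\S5]{BS} and Theorem \ref{types},
\[ \Phi^{H'}LY\simeq L^f_{f'(H')-1}\Phi^{H'}Y, \]
where $L^f_{-1}=0$. For $Y\in\sJ_f$ this is zero if $H'\neq H$, and it is $\Psi Y$ if $H'=H$. The functor $\Phi^H$ identifies the $A$-spectra concentrated at $H$ with $\Fun(BW,\Sp)$, so $\Psi$ is fully faithful on the quotient. Moreover $LY\simeq LY\otimes EW_+$. By compactness, $LY$ is a retract of its product with a finite skeleton of $EW_+$, so $\Psi Y\in\sM$. Finally, if $Y$ has type function $f$, then $\Psi(A/H_+\otimes Y)$ generates $\sM$. This proves the claim.

Choose $Z\in\sT_A$ with $[Z]=\nu e_A$ and $\nu>0$. Then $[\Phi^HZ]=\nu e_W$. By Proposition \ref{local}, after replacing $Z$ by a multiple we have $[\Psi Z]=0$ in $K_0(\sD_m(W))$. Hence $[\Psi(Z\otimes X)]=0$ in $K_0(\sM)$. The inclusion of a dense subcategory is injective on $K_0$ \cite[2.3]{ThClass}, and the sequence
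\[ K_0(\sJ_{f'})\longrightarrow K_0(\sJ_f)\longrightarrow K_0(\sJ_f/\sJ_{f'}) \]
is exact. So some $X'\in\sJ_{f'}$ has the same class as $Z\otimes X$. It satisfies $\chi(\Phi^AX')=\nu\chi(\Phi^AX)\neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oliver}]
The compact $R$-modules form the idempotent completion of $\sT_A/\sJ$, and (i) says that $e_A$ vanishes in its rational $K_0$. By the two facts about $K_0$ just used, this holds if and only if a nonzero multiple of $e_A$ is the class of an object of $\sJ$. By Lemma \ref{burnside}, that is equivalent to (ii).

If $g$ generates $A/H$, then $\chi(\Phi^AX)$ is the Lefschetz number of $g$ on $H_*(\Phi^HX;\bQ)$. Indeed, both numbers are additive in $X$ and they agree on orbits. Thus (ii) implies (iii).

Assume (iii). Taking a sum, we find an object of $\sJ$ whose type function $f$ vanishes at every subgroup with cyclic quotient. Each $H\neq A$ lies in such a subgroup $H'$ with $\rk(H'/H)=\rk(A/H)-1$. Hence $f(H)\leq\rk(A/H)-1$. The object of Theorem \ref{exist} therefore lies in $\sJ_f\subset\sJ$, which proves (ii).

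For the last statement, let $\rk A\geq n+2$. Then the object $X$ of Theorem \ref{exist} is $K(n)$-acyclic. By Lemma \ref{burnside} and \cite[2.1]{ThClass}, it is built from finitely many $p$-local cells. Clearing denominators and suspending by a representation, we obtain the required complex $Y$. If $\rk A\leq n+1$, choose $H$ of rank at most $n$ with cyclic quotient. For $K(n)$-acyclic $Y$, Theorem \ref{types} shows that $Y^H$ is rationally acyclic, so $\chi(Y^A)=1$.
\end{proof}

The optimal losses of type under passage to fixed points have recently been determined for all $p$-groups \cite{OAI}. Proposition \ref{local} detects only rank, so it does not answer the following question.

\begin{prob}\label{problem}
Does Theorem \ref{oliver}(i)--(iii) hold for all finite $p$-groups, with $H$ running over the normal subgroups with cyclic quotient?
\end{prob}

\subsection{Categories with group action}

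Put $L=L_n^f\bS_{(p)}$ and $R=F(EG_+,L)$. If $\sA$ is $L_n^f$-local, then $K_G(\sA)$ is a module over $K_G(\Perf(L))$ \cite[\S2]{CMNN}. Passage to underlying modules makes the latter an algebra over $K_G(R)$. Note that $R\otimes X=0$ whenever $X\in \sT_G$ has underlying type greater than $n$.

\begin{proof}[Proof of Theorem \ref{borel}]
For (i), it suffices to treat $\Phi^AK_A(R)$. The function $H\mapsto\max(n+1-\rk H,0)$ is admissible, and $R\otimes X=0$ for an $X$ that realizes it. Hence $\hgt\Phi^HR\leq\max(n-\rk H,-1)$. If $A/N$ is cyclic, then $\rk N\geq r-1$. Theorem \ref{main} now gives (i) for $k\geq 1$. If $k=0$, then $r\geq n+2$, and $R\otimes X=0$ for the $X$ of Theorem \ref{exist}. By Lemma \ref{burnside}, $e_A$ then vanishes in $\pi_0K_A(R)^A\otimes\bQ$.

For (ii), Theorem \ref{quote}(vi) gives a map from $K(B)$ to a Lubin--Tate spectrum $E$ of height $n+1$. We obtain ring maps
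\[ K_A(\Perf(B))\longrightarrow F(EA_+,K(B))\longrightarrow F(EA_+,E). \]
The geometric fixed points of the last term have height $n+1-r$ \cite[\S3]{BHN}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{artin}]
Suppose that $H\leq G$ maps onto $A=C_p^{n+2}$, and let $Y$ be the $A$-complex of Theorem \ref{oliver}. The finite $G$-complex $\mathrm{Map}_H(G,Y)$ has the $K(n)$-homology of a point and has fixed set $Y^A$. Its class in $K_0(\Fun(BG,\Perf(L)))$ is therefore $1$. Counting cells, we see that the nonzero integer $\chi(Y^A)-1$ is a linear combination of classes of proper orbits in this ring. By the projection formula, $K_*(\sA^{hG})\otimes \bQ$ is generated by transfers from proper subgroups. Now induct on $|G|$.
\end{proof}

\section{Appendix: rational ring spectra}\label{appendix}

We prove Proposition \ref{rat2}. Let $d=|C|$ and $F=\bQ(\zeta_d)$. Let $\sV$ be the $\infty$-category of complexes of $F$-vector spaces with $C$-action, or equivalently with a grading by weights in $\bZ/d$. Write $F(w)$ for the line of weight $w$. For a commutative algebra $B$ in $\sV$, the compact $B$-modules in $\sV$ form the category $\Perf(B[C])$. Put
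\[ \Lambda_*(B)=e_C\,\pi_*(K(B[C])/p). \]
This is a module over $e_CR(C)_{(p)}=\bZ_{(p)}[\zeta_d]$, in which $1-[F(w)]$ is a unit for $w\neq 0$.

\begin{lem}\label{cell}
Let $x\in\pi_mB$ have weight $w\neq0$, and put $B'=B\otimes_{\Sym(\Sigma^mF(w))}F$. Then $\Lambda_*(B)\to\Lambda_*(B')$ is injective.
\end{lem}

\begin{proof}
If $m$ is even, then $B'$ is the cofiber of $x$ as a $B$-module. Extension of scalars followed by restriction of scalars is then multiplication by the unit $1-[F(w)]$.

Let $m$ be odd. We shall view $B'$ as a twisted affine line over $B$. Let $\Gamma=\mathbb G_a\rtimes\mathbb G_m$ be the group of affine transformations of the line over $F$. Its characters generate $\Perf(B\Gamma)$. Hence pushforward to $B\mathbb G_m$ identifies the quasicoherent sheaves on $B\Gamma$ with the modules over the cohomology algebra $\Sym(\Sigma^{-1}\xi)$ of $\mathbb G_a$, where $\xi$ is a generating character of $\mathbb G_m$. Under this identification, the algebra of functions on $\mathbb A^1/\Gamma$ becomes the augmentation $F$.

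Since $m+1$ is even, $\xi\mapsto\Sigma^{m+1}F(w)$ defines a symmetric monoidal functor from graded complexes to $\sV$. Thus $x$ makes $\Perf(B[C])$ an algebra over $\Perf(B\Gamma)$. For a $\Perf(B\Gamma)$-linear category $\sM$, put
\[ E(\sM)=K\big(\sM\otimes_{\Perf(B\Gamma)}\Perf(B[C])\big)/p. \]
Then $E(\Perf(B\Gamma))=K(B[C])/p$ and $E(\Perf(\mathbb A^1/\Gamma))=K(B'[C])/p$. The functor $E$ is localizing, and it is $\mathbb A^1$-invariant because $p$ is invertible in $F$ \cite{Tabuada}. Consider the exact sequence
\[ \sN\longrightarrow\Perf(\mathbb P^1/\Gamma)\longrightarrow\Perf(\mathbb A^1/\Gamma), \]
where $\sN$ consists of the complexes supported at $\infty$.

Let $\pi\colon\mathbb P^1/\Gamma\to B\Gamma$ be the projection. Let $\mathcal L$ be the twist of $\mathcal O(-\infty)$ by the character that makes its fiber at $\infty$ trivial. Since $\pi_*\mathcal O=\mathcal O$ and $\pi_*\mathcal L=0$, the map
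\[ \rho=E(\pi_*)-E(\pi_*(\mathcal L\otimes-)) \]
is a left inverse of $E(\pi^*)$.

On the formal neighborhood of $\infty$, with coordinate $z$, the bundle $\mathcal L$ is given by a cocycle $c\in1+z\mathcal O(\Gamma)[[z]]$. The cocycle $\exp(t\log c)$ has coefficients that are polynomial in $t$. Tensoring with the line bundle it defines gives a $\Perf(B\Gamma)$-linear functor $\sN\to\sN\otimes_F\Perf(F[t])$. This functor is the identity at $t=0$ and is $\mathcal L\otimes-$ at $t=1$. So $\rho$ vanishes on $E(\sN)$.

If a class $\alpha\in\pi_*E(\Perf(B\Gamma))$ vanishes on $\mathbb A^1/\Gamma$, then $\pi^*\alpha$ comes from $E(\sN)$. Hence $\alpha=\rho\pi^*\alpha=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rat2}]
Start with $B=S\otimes F$ and kill classes of nonzero weight, one at a time. By the small object argument we reach an algebra $B_\infty$ whose homotopy is concentrated in weight zero. Lemma \ref{cell} and passage to filtered colimits show that $\Lambda_*(B)\to\Lambda_*(B_\infty)$ is injective. The map $B_\infty^{hC}\to B_\infty$ is an equivalence, so the action on $B_\infty$ is trivial. Therefore $S\to B_\infty$ factors through $S\co C=0$. Thus $B_\infty=0$ and $\kappa_C(B)/p=0$.

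Extension and restriction of scalars factor multiplication by $[F:\bQ]$ on $\kappa_C(S)$ through $\kappa_C(B)$. Hence the commutative ring spectrum $L_{T(1)}\kappa_C(S)$ is rationally trivial. It is zero by Theorem \ref{quote}(i).
\end{proof}

\end{document}
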